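\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\alg}{\mathsf{ALG}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lim}{Lim}

\title{Spin glass order in the quantum Heisenberg model\\ on complete and random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

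\begin{document}
\maketitle

\begin{abstract}
We prove that the quantum Heisenberg version of the Sherrington--Kirkpatrick model has a positive Edwards--Anderson order parameter at low temperature, for every spin $S$ including $S=1/2$. This was predicted by Bray and Moore in 1980. We prove the same for the Heisenberg anti-ferromagnet (the Quantum Max-Cut Hamiltonian) on random graphs of large constant average degree, and for random $2$-local Hamiltonians. For the last model we deduce that no stable algorithm prepares the low-temperature Gibbs state in quantum Wasserstein distance.

For classical spins, one integration by parts ties the average energy to the average overlap, and Huang, Perkins, and Potechin showed that this identity survives on sparse random graphs. We iterate the identity along paths. When the overlap vanishes this gives an infrared bound, without reflection positivity, and that bound contradicts the uncertainty principle.
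\end{abstract}

\section{Introduction}

A classical spin glass freezes at low temperature: each spin settles on a direction dictated by the disorder. For quantum spins freezing is not automatic. The components of a spin do not commute, so the spin fluctuates even at zero temperature, and these fluctuations may be strong enough to melt the glass.

In the classical Sherrington--Kirkpatrick (SK) model, freezing is detected by the overlap of two independent samples, and the proof that it occurs is short~\cite{ALR}. Gaussian integration by parts expresses the average energy through the mean squared overlap. If the overlap vanished, the energy would eventually drop below the ground state energy. Freezing also has algorithmic consequences. El Alaoui, Montanari, and Sellke~\cite{AMS} combined it with disorder chaos to rule out stable sampling algorithms. Huang, Perkins, and Potechin~\cite{HPP} carried this argument to the Ising anti-ferromagnet on sparse random graphs, with the Stein--Chen identity taking over the role of Gaussian integration by parts.

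The rotation-invariant quantum analogue of the SK model is the Heisenberg spin glass. Bray and Moore~\cite{BM} introduced it and predicted, using replicas, that it freezes for every spin $S$. The delicate case is $S=1/2$. Sachdev and Ye~\cite{SY} found that an $\mathrm{SU}(M)$ generalization has a spin liquid ground state in the large $M$ limit, a solution that later led to the SYK model. For $\mathrm{SU}(2)$ and $S=1/2$, numerical work supports a transition at $\beta\approx 7$ to a phase with weak spin glass order~\cite{GR,KMGP}.

Rigorous work has concentrated on the Ising model in a transverse field. Leschke, Manai, Ruder, and Warzel~\cite{LMRW} proved that its overlap is nonzero at low temperature and small field. This is the closest earlier result that we know. Manai and Warzel~\cite{MW} later gave a Parisi formula for the same model. That model has a path integral with positive weights, and a small parameter connecting it to a classical model. The spin-$1/2$ Heisenberg model has neither, and we know of no earlier proof that it freezes. On the algorithmic side, Anschuetz~\cite{An} and Zlokapa, Kiani, and Anschuetz~\cite{ZKA} showed that suitable forms of glassiness obstruct stable quantum algorithms. The latter paper uses replica calculations to decide which random Pauli Hamiltonians are glassy.

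In this paper we prove that the Heisenberg spin glass freezes for every $S$.

\subsection{Main Results}

Fix $S\in\{\frac12,1,\frac32,\dots\}$. Let $S_i=(S_i^1,S_i^2,S_i^3)$, $i\in[n]$, be the spin operators on $(\mathbb{C}^{2S+1})^{\otimes n}$, so that $[S_i^1,S_i^2]=\mathrm{i}S_i^3$ cyclically and $S_i\cdot S_i=S(S+1)$. We study three Hamiltonians:
\[
H_{\SK}=\frac1{\sqrt n}\sum_{i<j}g_{ij}\,S_i\cdot S_j,\qquad
H_{G}=\frac1{\sqrt d}\sum_{ij\in E(G)}S_i\cdot S_j,\qquad
H_{\loc}=\frac1{\sqrt{3n}}\sum_{i<j}\sum_{a,b=1}^3g_{ij}^{ab}\,S_i^aS_j^b .
\]
The $g$'s are independent standard Gaussians, and $G\sim\mathbb{G}(n,d/n)$ is an Erd\H{o}s--R\'enyi graph. For $S=1/2$, $H_G$ is the Quantum Max-Cut Hamiltonian up to an affine change, and $H_\loc$ is the random $2$-local Pauli Hamiltonian.

The \emph{Gibbs state} is $\rho=e^{-\beta H}/Z$, and $\av{O}=\Tr\rho O$. The \emph{Edwards--Anderson order parameter} is
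\[
q_n=\sum_{a,b=1}^3\E\av{S_1^aS_2^b}^2 .
\]
For $H_\SK$ and $H_G$ it equals $\frac13\E\av{S_1\cdot S_2}^2$. Put
\[
s=\frac{S(S+1)}3,\qquad \beta_0(S)=\frac{2.03}{s-0.19}.
\]
In particular $\beta_0(1/2)<34$.

\begin{theorem}\label{thm:dense}
For every $S$ and every $\beta\ge\beta_0(S)$, both $H_\SK$ and $H_\loc$ satisfy $\liminf_{n\to\infty}q_n>0$.
\end{theorem}

\begin{theorem}\label{thm:sparse}
For every $S$ and every $\beta\ge\beta_0(S)$ there are $\epsilon>0$ and $d_0$ such that, for all $d\ge d_0$, $H_G$ satisfies $\liminf_{n\to\infty}q_n\ge\epsilon$.
\end{theorem}

The order in Theorem~\ref{thm:sparse} is not ferromagnetic, because the mean squared magnetization is $O(d^{-1/2})$ (see the end of Section~\ref{sec:commutator}).

Our third result concerns state preparation. We use the normalized quantum Wasserstein distance of De Palma, Marvian, Trevisan, and Lloyd~\cite{DMTL}:
\[
W(\rho,\rho')=\frac1n\max\big\{\Tr O(\rho-\rho'):\ O=O^*,\ \|O\|_L\le1\big\},\qquad \|O\|_L=2\max_i\min_{O_i}\|O-O_i\|,
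\]
where $O_i$ ranges over Hermitian operators acting trivially on site $i$. An algorithm is \emph{stable} if a small change in the couplings causes a small change in its output state; see Definition~\ref{def:stable}. Its running time is not restricted.

\begin{theorem}\label{thm:hard}
Let $\beta\ge\beta_0(S)$ and let $\rho_g$ be the Gibbs state of $H_\loc$ with couplings $g$. The output $\rho_g^\alg$ of any stable algorithm satisfies
\[
\liminf_{n\to\infty}\E\,W(\rho^\alg_g,\rho_g)>0 .
\]
\end{theorem}

The threshold $\beta_0$ is not sharp, and our lower bound on $q_n$ depends on $\beta$, so ground states are not covered. We do not prove that the magnetization of $H_\SK$ vanishes. We prove disorder chaos, and hence Theorem~\ref{thm:hard}, only for $H_\loc$.

\subsection{Techniques}

We follow the plan of~\cite{HPP}. First, integration by parts, in Gaussian or Stein--Chen form, shows that the overlap is nonzero. Second, disorder chaos turns a nonzero overlap into hardness.

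The first step is the difficult one here. With $B=S_1\cdot S_2$, the energy--overlap identity for $H_\SK$ reads
\[
\frac1n\E\av{H_\SK}=-\frac\beta2\Big(\E D(B,B)-\E\av{B}^2\Big)+o(1),
\]
where $D$ is the Duhamel two-point function. For Ising spins $D(B,B)=1$. For quantum spins it is unknown, and it can decay like $1/\beta$. So the energy no longer determines the overlap, and the identity alone gives no contradiction. For the same reason we cannot transfer the overlap from dense to sparse models by comparing free energies, as is done in~\cite{HPP}. We transfer the integration by parts itself, and treat the three models together.

Let $J$ be the centered matrix of couplings, and suppose that the overlap vanishes. The argument has three parts.
\begin{enumerate}
\item Integrating by parts along a whole path computes the susceptibility of the eigenmodes of $J$ in terms of a sequence $\mu_1,\mu_2,\dots$. Heuristically $\mu_r=x^r$, where $x$ is the susceptibility of one spin.
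\item There is no positive path measure, so it is not clear that the $\mu_r$ are the moments of anything. We prove that they are, by adding a random field of size $n^{-1/2}$ and expanding the square of a Hermitian operator. As the spectrum of $J$ starts at $-2$, we get $x\le1$. Hence the mode with eigenvalue $\lambda$ has susceptibility at most $1/(2+\lambda)$. This is our \emph{infrared bound}.
\item A mode with small susceptibility can fluctuate only at a cost in energy. Summing over the modes, we find that the fluctuations are too small to account for $S_i\cdot S_i=S(S+1)$.
\end{enumerate}
The criterion $x\le1$ for a stable paramagnet is the one in~\cite{BM}, and its link with the edge of the spectrum goes back to~\cite{TAP}. The third part is the method of Dyson, Lieb, and Simon~\cite{DLS}, with the refinement of Kennedy, Lieb, and Shastry~\cite{KLS}. In those papers the infrared bound comes from reflection positivity. The underlying inequality of Falk and Bruch~\cite{FB} is also used in~\cite{LMRW}. What is new here is the derivation of an infrared bound from the vanishing of the overlap.

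\subsection{Organization}

Section~\ref{sec:overview} fixes notation and derives the theorems from three intermediate statements. Section~\ref{sec:ibp} develops the integration by parts. The three statements are proved in Sections~\ref{sec:infrared}, \ref{sec:commutator}, and~\ref{sec:chaos}. Appendix~\ref{app:edge} treats the bottom of the spectrum of $J$.

\section{Overview of the proof}\label{sec:overview}

\paragraph{A common form for the models}
We use a set $V$ of $N$ \emph{vertices}. Each vertex $v$ belongs to a site and carries operators $X_v=(X_v^a)_{a\le m}$, where $mN=3n$.
\begin{itemize}
\item For $H_\SK$ and $H_G$, take $V=[n]$, $m=3$, and $X_v=S_v$.
\item For $H_\loc$, take $V=[n]\times[3]$, $m=1$, and $X_{(i,a)}=S_i^a$.
\end{itemize}
Let $B_{uv}=X_u\cdot X_v$. Then
\[
H=\sum_{\{u,v\}}\Big(J_{uv}+\frac\kappa N\Big)B_{uv},
\]
summed over pairs of vertices at different sites. In the Gaussian models $J_{uv}\sim\mathcal N(0,1/N)$ and $\kappa=0$. In the graph model $J_{uv}=(\bA_{uv}-d/n)/\sqrt d$ and $\kappa=\sqrt d$, where $\bA$ is the adjacency matrix. We put $J_{uv}=0$ when $u,v$ belong to the same site.

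All tuples of vertices at distinct sites are equivalent in law. For $H_\loc$ this uses the rotation that cyclically permutes the axes at one site. We write $\nu(d\lambda)=\frac1{2\pi}\sqrt{4-\lambda^2}\,d\lambda$ for the semicircle law on $[-2,2]$.

\paragraph{Duhamel moments}
For operators $O_1,\dots,O_r$ define
\begin{align}
D(O_1,\dots,O_r)&=\frac1Z\,\partial_{z_1}\cdots\partial_{z_r}\Tr e^{-\beta H+\sum_jz_jO_j}\Big|_{z=0}\notag\\
&=\sum_\pi\int\Tr\big(O_1\rho^{t_1}O_{\pi(2)}\rho^{t_2}\cdots O_{\pi(r)}\rho^{t_r}\big)\,dt .\label{eq:duhamel}
\end{align}
Here $\pi$ runs over the orderings of $2,\dots,r$, and $t$ runs over the simplex $t_j\ge0$, $\sum t_j=1$, of volume $1/(r-1)!$. The form $D$ is symmetric and multilinear, it is real on Hermitian operators, and $D(O)=\av O$. H\"older's inequality gives $|D(O_1,\dots,O_r)|\le\prod_j\|O_j\|$. On Hermitian operators $D(\cdot,\cdot)$ is an inner product, and $D(O,O)\le\av{O^2}$.

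\begin{lemma}[\cite{FB,DLS}]\label{lem:FB}
For Hermitian $O$ we have $\av{[O,[H,O]]}\ge0$, and for every $\omega>0$,
\[
\av{O^2}\le\Big(\frac1\beta+\frac\omega4\Big)\beta D(O,O)+\frac1{4\omega}\av{[O,[H,O]]}.
\]
\end{lemma}
\begin{proof}
Let $p_j$ be the eigenvalues of $\rho$. In an eigenbasis put $x_{jk}=\log(p_j/p_k)$ and $w_{jk}=|O_{jk}|^2(p_j-p_k)/x_{jk}\ge0$, interpreted by continuity when $p_j=p_k$. Then
\[
D(O,O)=\sum w_{jk},\qquad \beta\av{[O,[H,O]]}=\sum w_{jk}x_{jk}^2,\qquad \av{O^2}=\sum w_{jk}\frac{x_{jk}}2\coth\frac{x_{jk}}2 .
\]
Now use $\frac x2\coth\frac x2\le1+\frac{|x|}2\le1+\frac{\beta\omega}4+\frac{x^2}{4\beta\omega}$.
\end{proof}

\paragraph{Vanishing overlap and a small field}
Fix $S$ and $\beta$. If the conclusion of Theorem~\ref{thm:dense} or~\ref{thm:sparse} fails, there is a sequence of systems with
\begin{equation}\label{eq:hyp}
n\to\infty\quad\text{and}\quad q_n\to0 .
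\end{equation}
In the graph model the sequence also has $d\to\infty$, and we may take $n$ as large as we like in terms of $d$. We take $n\ge d^2$, and large enough that \eqref{eq:bass} holds with probability $1-o(1)$. \emph{We assume \eqref{eq:hyp} in the next two propositions and throughout Sections~\ref{sec:ibp}--\ref{sec:commutator} and the appendix.}

For an integer $K\ge1$, let the $h_v^a\sim\mathcal N(0,K^2/N)$ be independent of each other and of $J$, and put
\[
H_K=H-\sum_vh_v\cdot X_v .
\]
While \eqref{eq:hyp} is assumed, $\av\cdot$ and $D$ refer to $H_K$. The notation $o(1)$ refers to the sequence \eqref{eq:hyp} with $K$ fixed. We write $\Lim$ for the limit along this sequence, followed by $K\to\infty$. It will be applied to countably many quantities, each bounded by a constant independent of $K$ up to an $o(1)$ error. After passing to subsequences, all these limits exist.

\paragraph{Three spectral measures}
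For a function $f$ on $\R$, define
\begin{align*}
\gamma_n(f)&=\frac1{3n}\E\sum_{a,u,v}f(J)_{uv}\av{X_u^aX_v^a},\\
\chi_n(f)&=\frac\beta{3n}\E\sum_{a,u,v}f(J)_{uv}D(X_u^a,X_v^a),\\
c_n(f)&=\frac1{3n}\E\sum_{a,u,v}f(J)_{uv}\av{[X_u^a,[H_K,X_v^a]]}.
\end{align*}
Expand $f(J)$ in real orthonormal eigenvectors $\psi$ of $J$. Each formula becomes a sum over the Hermitian operators $O=\sum_v\psi_vX_v^a$. So all three are positive measures, and Lemma~\ref{lem:FB} gives, for functions $\varphi\ge0$ and $\omega>0$,
\begin{equation}\label{eq:modes}
\gamma_n(\varphi)\le\chi_n\Big(\frac\varphi\beta+\frac{\varphi\omega}4\Big)+c_n\Big(\frac\varphi{4\omega}\Big).
\end{equation}
We have $\gamma_n(1)=s$. The first moment $\gamma_n(\lambda)$ is a multiple of the average energy of the couplings $J$. It is bounded by Lemma~\ref{lem:ibp}. The next two propositions control the right side of \eqref{eq:modes}.

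\begin{proposition}[Infrared bound]\label{prop:infrared}
For every polynomial $f$ that is nonnegative on $\R$,
\[
\Lim\chi_n(f)\le\int\frac{f(\lambda)}{2+\lambda}\,\nu(d\lambda).
\]
\end{proposition}

\begin{proposition}\label{prop:commutator}
For every polynomial $f$ that is positive on $\R$, $\ c_n(f)\le-2\gamma_n(\lambda)\,\nu(f)+o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:dense} and~\ref{thm:sparse}]
Assume \eqref{eq:hyp} and let $\eta=-2\Lim\gamma_n(\lambda)$. Proposition~\ref{prop:commutator} with $f=1$ shows that $\eta\ge0$. For $\delta>0$ take
\[
\varphi(\lambda)=(1-\lambda)_+,\qquad\omega(\lambda)=\sqrt{(\eta+\delta)\big((2+\lambda)_++\delta\big)} .
\]
The two functions on the right of \eqref{eq:modes} are continuous and grow at most polynomially. Each is bounded above on $\R$ by a positive polynomial that is within $\delta$ of it on $[-2,2]$. To find one, approximate on $[-3,3]$, then add a small constant and a high even power of $2\lambda/5$.

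Apply the two propositions to these polynomials, use $1-\lambda\le\varphi$, and let $\delta\to0$. This gives
\begin{equation}\label{eq:final}
s+\frac\eta2\le\frac L\beta+\frac{I\sqrt\eta}2,
\end{equation}
where
\begin{align*}
I&=\int\frac{\varphi\,d\nu}{\sqrt{2+\lambda}}=\frac1{2\pi}\int_{-2}^1(1-\lambda)\sqrt{2-\lambda}\,d\lambda=\frac{58}{15\pi},\\
L&=\int\frac{\varphi\,d\nu}{2+\lambda}=\frac1\pi\int_0^{2\pi/3}(1+2\cos\theta)(1+\cos\theta)\,d\theta=\frac43+\frac{5\sqrt3}{4\pi}.
\end{align*}
Since $I\sqrt\eta/2\le\eta/2+I^2/8$, \eqref{eq:final} implies $s\le I^2/8+L/\beta$. But $I^2/8<0.19$ and $L<2.03$, so $\beta<\beta_0(S)$.
\end{proof}

\paragraph{Disorder chaos and stable algorithms}
Now consider $H_\loc$, with no field and without assuming \eqref{eq:hyp}. Let $g_t=\sqrt{1-t}\,g+\sqrt t\,g'$, where $g'$ is an independent copy of $g$. The following is the definition of~\cite{AMS,HPP}, with the quantum distance in place of the classical one.

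\begin{definition}\label{def:stable}
An algorithm maps $g$ to a density matrix $\rho_g^\alg$. It is \emph{stable} if
\[
\lim_{t\to0}\limsup_{n\to\infty}\E\,W(\rho_g^\alg,\rho_{g_t}^\alg)=0 .
\]
\end{definition}

For $u,v$ at different sites put $C_{uv}(g)=\Tr\rho_gX_uX_v$. Then $\E C_{uv}(g)^2=q_n/9$.

\begin{lemma}\label{lem:chaos}
For every $\beta$ and every $t\in(0,1]$, $\ \E[C_{uv}(g)C_{uv}(g_t)]\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For any signs $\varepsilon_{uv}$, consider $O=N^{-2}\sum\varepsilon_{uv}X_uX_v$, summed over ordered pairs at different sites. At most $6N$ terms involve a given site, so $\|O\|_L\le4S^2/n$. Choosing the signs suitably and using $|C_{uv}|\le S^2$, we get
\[
\frac1{N^2}\sum_{u,v}\big(C_{uv}(g)-C_{uv}(g_t)\big)^2\le8S^4\,W(\rho_g,\rho_{g_t}).
\]
By Lemma~\ref{lem:chaos}, the left side has expectation $2q_n/9+o(1)$ for each fixed $t>0$. Since $g_t$ has the same law as $g$, the triangle inequality yields
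\[
2\,\E\,W(\rho_g^\alg,\rho_g)+\E\,W(\rho_g^\alg,\rho_{g_t}^\alg)\ge\frac{q_n}{36S^4}-o(1).
\]
Let $n\to\infty$ and then $t\to0$, and apply Theorem~\ref{thm:dense}.
\end{proof}

\section{Integration by parts when the overlap vanishes}\label{sec:ibp}

We first check that the field does not create order.

\begin{lemma}\label{lem:field}
For each $K$, the order parameter $q_{n,K}$ of $H_K$ tends to $0$.
\end{lemma}
\begin{proof}
Let $\rho_0,\rho_K$ be the Gibbs states of $H,H_K$, with partition functions $Z_0,Z_K$. Their relative entropy is
\[
\mathrm{KL}=\Tr\rho_K(\log\rho_K-\log\rho_0)=\beta\sum_v\av{h_v\cdot X_v}-\log(Z_K/Z_0).
\]
The function $\log Z_K$ is convex in the centered variable $h$, so $\E\log(Z_K/Z_0)\ge0$. Gaussian integration by parts gives $\E[h_v^a\av{X_v^a}]\le\beta K^2S^2/N$. Thus $\E\,\mathrm{KL}\le m\beta^2K^2S^2$.

On two copies of the system, define the overlap $R=\frac1n\sum_{i,a}S_i^a\otimes S_i^a$. It is Hermitian and bounded, and
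\[
\E\Tr\rho_0^{\otimes2}R^2=q_n+O(1/n),\qquad\E\Tr\rho_K^{\otimes2}R^2=q_{n,K}+O(1/n).
\]
Fix $\delta>0$ and let $\Pi$ be the spectral projection on $\{|R|>\delta\}$. Relative entropy decreases under the measurement $\{\Pi,1-\Pi\}$, so
\[
\Tr(\rho_K^{\otimes2}\Pi)\cdot\log\frac1{\Tr(\rho_0^{\otimes2}\Pi)}\le2\,\mathrm{KL}+\log2 .
\]
By \eqref{eq:hyp}, $\Tr(\rho_0^{\otimes2}\Pi)\to0$ in probability. Hence $\Tr(\rho_K^{\otimes2}\Pi)\to0$ in probability, and $\limsup q_{n,K}\le\delta^2$.
\end{proof}

Next, a Duhamel moment is negligible if some site occurs in it only once.

\begin{lemma}\label{lem:once}
Let $O',O_2,\dots,O_r$ be non-random Hermitian operators of bounded norm, acting on a bounded number of sites. If none of them acts on the site of $v$, then $\E|D(X_v^aO',O_2,\dots,O_r)|\to0$.
\end{lemma}
\begin{proof}
The expectation is the same for all $N-O(1)$ admissible vertices $v$. For suitable random signs $\varepsilon_v$,
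\[
\frac1N\sum_v|D(X_v^aO',O_2,\dots,O_r)|=D(O'Y,O_2,\dots,O_r),\qquad Y=\frac1N\sum_v\varepsilon_vX_v^a,
\]
with both sums over admissible $v$. We have $\|Y\|\le S$ and
\[
\E\av{Y^2}\le N^{-2}\sum_{u,v}\E|\av{X_u^aX_v^a}|\le\sqrt{q_{n,K}}+O(1/n)\to0 .
\]
By \eqref{eq:duhamel} and H\"older's inequality for Schatten norms, $|D(O'Y,O_2,\dots,O_r)|\le C\int\|Y\rho^{t_1}\|_{1/t_1}\,dt$.

The Araki--Lieb--Thirring inequality~\cite{Ar} states that $\Tr(PQP)^p\le\Tr P^pQ^pP^p$ for $P,Q\succeq0$ and $p\ge1$. With $P=\rho^t$, $Q=Y^2$, and $p=1/(2t)$, it gives
\[
\|Y\rho^t\|_{1/t}\le\av{|Y|^{1/t}}^t\le S^{1-2t}\av{Y^2}^t\qquad(0<t\le1/2).
\]
For $t>1/2$, H\"older's inequality gives $\|Y\rho^t\|_{1/t}\le\av{Y^2}^{1/2}$. The lemma follows by bounded convergence.
\end{proof}

We regard $J_{uv}$ as a variable on the edge $uv$, and $h_v^a$ as a variable on an edge joining $v$ to an extra vertex $*$. If $y$ is one of these variables, then
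\begin{equation}\label{eq:derivative}
\partial_yD(O_1,\dots,O_r)=D(O_1,\dots,O_r,T_y)-D(O_1,\dots,O_r)D(T_y),
\end{equation}
where $T_y=-\beta B_{uv}$ for $y=J_{uv}$, and $T_y=\beta X_v^a$ for $y=h_v^a$.

Call $F$ \emph{regular} if it is a product of boundedly many Duhamel moments of non-random operators of bounded norm. By \eqref{eq:derivative}, the partial derivatives of $F$ of any fixed order are bounded, uniformly in $n,d,K$ and in the values of the variables.

\begin{lemma}\label{lem:ibp}
Let $F$ be regular, let $y_1,\dots,y_e$ be distinct variables, and let $k_1,\dots,k_e\ge1$ be fixed integers. Let $\ell$ of the $y_j$ be field variables. If all $k_j\le2$, then
\[
\E\Big[F\prod_jy_j^{k_j}\Big]=K^{2\ell}N^{-e}\big(\E[\partial F]+o(1)\big),
\]
where $\partial$ is the mixed derivative in the variables with $k_j=1$. If some $k_j\ge3$, the left side is $o(N^{-e})$.
\end{lemma}
\begin{proof}
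Every variable $y$ satisfies $\E|y|=o(1)$ and $\E|y|^k=o(1/N)$ for $k\ge3$. Its variance is $(1+o(1))/N$, or $K^2/N$ for a field variable. For a smooth function $f$ with bounded derivative,
\begin{equation}\label{eq:stein}
\E[yf(y)]=\Var(y)\,\E f'(y^*).
\end{equation}
For Gaussian $y$ this is integration by parts, with $y^*=y$. For an edge variable of $G$ it is the Bernoulli form of the Stein--Chen identity, with $y^*$ uniform on the interval between the two values of $y$. In both cases $\E|y^*|=o(1)$. Also $\E[y^2f(y)]=\Var(y)\,\E f(y^{**})$, where $y^{**}$ has the law of $y$ biased by $y^2$, and $\E|y^{**}|=\E|y|^3/\Var(y)=o(1)$.

The variables are independent. Apply \eqref{eq:stein} to each one with $k_j=1$, and the second identity to each one with $k_j=2$. If a variable with $k_j\ge3$ remains, bound it by its absolute moment. Otherwise, use that $\partial F$ is Lipschitz to replace each $y_j^*$ or $y_j^{**}$ by $y_j$, at a cost of $o(1)$.
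\end{proof}

\begin{corollary}\label{cor:forest}
Suppose that the edges of $y_1,\dots,y_e$ form a forest whose vertices, other than $*$, are at distinct sites. For non-random operators $O_j$ of bounded norm,
\[
\E\,\partial_{y_1}\cdots\partial_{y_e}D(O_1,\dots,O_r)=\E D(O_1,\dots,O_r,T_{y_1},\dots,T_{y_e})+o(1).
\]
\end{corollary}
\begin{proof}
Iterate \eqref{eq:derivative}. Each term other than the one displayed has a factor $D((T_{y_j})_{j\in U})$ with $U$ nonempty. The forest formed by $U$ has a leaf other than $*$. The site of that leaf occurs only once in the factor, so Lemma~\ref{lem:once} applies.
\end{proof}

\paragraph{Counting shapes}
We will expand polynomials in $J$ and $h$ as sums over walks, and group the terms by \emph{shape}. A shape is a connected rooted multigraph, with $w$ non-root vertices and $e$ distinct edges. Fix the label of the root. By Lemma~\ref{lem:ibp}, the sum over all labelings of the shape, with regular coefficients, has expectation $O(N^{w-e})$. Since $w\le e$, this is $O(1)$. It is $o(1)$ unless the shape is a tree whose edges have multiplicity at most two. Labelings that use a site twice contribute $o(1)$.

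In particular, for a polynomial $p$ and $Y_v^a=\sum_up(J)_{vu}X_u^a$,
\begin{equation}\label{eq:moments}
\E\av{(Y_v^a)^2}=O(1),\qquad\E D(Y_v^a,Y_v^a)^2=O(1),\qquad\E(p(J)\one)_v^4=O(1),
\end{equation}
because each of these expands into two or four walks starting at $v$.

\section{From the overlap to an infrared bound}\label{sec:infrared}

For vertices $v_1,\dots,v_r$ at distinct sites, define
\[
\mu_{r,n}=\frac{\beta^r}m\sum_{a\le m}\E D\big(X_{v_1}^a,B_{v_1v_2},\dots,B_{v_{r-1}v_r},X_{v_r}^a\big)\quad(r\ge1),\qquad\mu_{0,n}=1,
\]
and let $\mu_r=\Lim\mu_{r,n}$. Note that $|\mu_r|\le(m\beta S^2)^r$.

Let $U_0=1$, $U_1=\lambda$, and $U_{j+1}=\lambda U_j-U_{j-1}$. These Chebyshev polynomials are orthonormal for $\nu$. They satisfy $\sum_jU_j(\lambda)z^j=(1-\lambda z+z^2)^{-1}$ for $|z|<1$ and $|\lambda|\le2$.

\begin{lemma}\label{lem:chebyshev}
For every $j\ge0$, $\ \chi_n(U_j)=(-1)^j\mu_{j+1,n}+o(1)$.
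\end{lemma}
\begin{proof}
Expand $\chi_n(\lambda^k)$ over walks $v_0,\dots,v_k$, rooted at $v_0$. Only walks on trees that use each edge at most twice contribute. The edges used once form the path from $v_0$ to $v_k$. If this path has length $j$, then by Lemma~\ref{lem:ibp} and Corollary~\ref{cor:forest} the shape contributes $(-1)^j\mu_{j+1,n}+o(1)$.

Recording the distance from $v_0$ is a bijection between these shapes and the nonnegative $\pm1$ paths of length $k$ from $0$ to $j$. Let $b_{kj}$ be the number of such paths. Then $\chi_n(\lambda^k)=\sum_jb_{kj}(-1)^j\mu_{j+1,n}+o(1)$. The recursion for $U_j$ gives $\lambda^k=\sum_jb_{kj}U_j$, and $b_{kk}=1$. The claim follows by induction.
\end{proof}

The next lemma is the reason for adding the field.

\begin{lemma}\label{lem:positive}
There is a compactly supported probability measure $P$ on $\R$ with $\mu_r=\int x^r\,P(dx)$ for all $r\ge0$.
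\end{lemma}
\begin{proof}
For $a,b\le m$ define Hermitian operators $\Phi_0^{ab}=\delta_{ab}$ and
\[
\Phi_k^{ab}=\frac{(-1)^{k-1}}{K^2}\sum_{v_1,\dots,v_k}h_{v_1}^bJ_{v_1v_2}\cdots J_{v_{k-1}v_k}X_{v_k}^a\qquad(k\ge1),
\]
where the sum is over vertices at distinct sites. We claim that
\begin{equation}\label{eq:hankel}
\frac1m\sum_{a,b}\E\av{\Phi_k^{ab}\Phi_l^{ab}}=\mu_{k+l,n}+O(K^{-2})+o(1).
\end{equation}

This is trivial for $k=l=0$. If exactly one index is $0$, the left side is a sum over single paths from $*$, and \eqref{eq:hankel} follows directly from Lemma~\ref{lem:ibp} and Corollary~\ref{cor:forest}.

For $k,l\ge1$ it is a sum over pairs of paths $*,v_1,\dots,v_k$ and $*,v_1',\dots,v_l'$. Only tree shapes contribute, and these are of two kinds.

If the paths meet only at $*$, there are two field variables, and the factor $K^4$ in Lemma~\ref{lem:ibp} cancels the normalization. Summing over $a$ turns the observable $X_{v_k}^aX_{v_l'}^a$ into $B_{v_kv_l'}$, which joins the two paths. By Corollary~\ref{cor:forest} the contribution is
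\[
\frac{\beta^{k+l}}m\sum_b\E D\big(X_{v_1}^b,B_{v_1v_2},\dots,B_{v_kv_l'},\dots,B_{v_2'v_1'},X_{v_1'}^b\big)+o(1)=\mu_{k+l,n}+o(1).
\]

Otherwise the paths share an initial segment. Then there is only one field variable, so the contribution is $O(K^{-2})+o(1)$, with a constant independent of $K$. This proves \eqref{eq:hankel}.

For real $p_0,\dots,p_r$ we have $\av{(\sum_kp_k\Phi_k^{ab})^2}\ge0$. Taking $\Lim$ in \eqref{eq:hankel} gives $\sum_{k,l}p_kp_l\mu_{k+l}\ge0$. By Hamburger's theorem, $(\mu_r)$ is the moment sequence of a probability measure. Its support is compact because $\mu_r$ grows at most exponentially.
\end{proof}

We also need the susceptibility to carry no weight below $-2$. This is immediate for the Gaussian models. The proof, including the graph model, is in Appendix~\ref{app:edge}.

\begin{lemma}\label{lem:edge}
For every real polynomial $p$, $\ \chi_n\big((2+\lambda)p^2\big)\ge-o(1)$.
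\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:infrared}]
For $x\in\R$ define the finite signed measure
\[
\xi_x(d\lambda)=\frac x{1+x\lambda+x^2}\,\nu(d\lambda)+\one_{\{|x|>1\}}\Big(x-\frac1x\Big)\delta_{-x-1/x}(d\lambda).
\]
We check that $\xi_x(U_j)=(-1)^jx^{j+1}$. For $|x|<1$ this follows from the generating function and orthonormality. For $|x|=1$ it follows by dominated convergence, since the density is at most $1/(2-|\lambda|)$ in absolute value. For $|x|>1$, the density is unchanged by $x\mapsto1/x$, so it contributes $(-1)^jx^{-j-1}$. The atom contributes the rest, because
\[
(x-1/x)\,U_j(-x-1/x)=(-1)^j(x^{j+1}-x^{-j-1}).
\]

Let $\xi=\int\xi_x\,P(dx)$, a signed measure with compact support. By Lemmas~\ref{lem:chebyshev} and~\ref{lem:positive}, $\Lim\chi_n(f)=\xi(f)$ for every polynomial $f$. By Lemma~\ref{lem:edge} and polynomial approximation, $\xi((2+\lambda)p^2)\ge0$ for every continuous $p$. On $(-\infty,-2)$, the measure $\xi$ comes only from the atoms with $x>1$, and these are positive. Taking $p$ supported in $(-\infty,-2)$ shows that $P((1,\infty))=0$.

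The atoms with $x<-1$ are negative. Finally, for $|\lambda|<2$ and every real $x$,
\[
\frac x{1+x\lambda+x^2}\le\frac1{2+\lambda},
\]
since this is equivalent to $(1-x)^2\ge0$. Thus $\xi(d\lambda)\le\nu(d\lambda)/(2+\lambda)$.
\end{proof}

\section{The double commutator and the average energy}\label{sec:commutator}

For a fixed polynomial $f$ we use the estimates
\begin{equation}\label{eq:wigner}
\E f(J)_{uv}^2=O(1/N)\quad(u\ne v),\qquad\E\big(f(J)_{vv}-\nu(f)\big)^2=O(1/N+1/d),
\end{equation}
where the term $1/d$ is absent in the Gaussian models. They follow from the usual proof of Wigner's theorem by counting walks~\cite{AGZ}. In the first estimate two labels are fixed, which loses a factor $N$. In the second, trees with every edge used exactly twice give the moments of $\nu$. Shapes with a cycle contribute $O(1/N)$, and trees with an edge used at least four times contribute $O(1/N+1/d)$.

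\begin{proof}[Proof of Proposition~\ref{prop:commutator}]
We split the sum defining $c_n(f)$ according to the sites of $u$ and $v$.

\emph{Different sites $i\ne j$.} Only the terms of $H_K$ acting on both sites survive in $[X_u^a,[H_K,X_v^a]]$. So this operator is a bounded linear combination of terms $(J_{u'v'}+\kappa/N)S_i^bS_j^c$, with $u',v'$ at the sites $i,j$. By Cauchy--Schwarz, each type of term contributes to $c_n(f)$ at most
\[
C\big(N\,\E f(J)_{uv}^2\big)^{1/2}\Big(N\,\E\big[(J_{u'v'}^2+\kappa^2/N^2)\av{S_i^bS_j^c}^2\big]\Big)^{1/2}.
\]
The first factor is bounded by \eqref{eq:wigner}. The second tends to $0$ by Lemmas~\ref{lem:ibp} and~\ref{lem:field}, since $\kappa^2/N\to0$.

\emph{The same site $i$.} Write the part of $H_K$ that acts on site $i$ as $F_i\cdot S_i$, where $F_i$ acts on the other sites. The commutation relations give
\[
[S_i^a,[H_K,S_i^b]]=F_i^aS_i^b-\delta_{ab}\,F_i\cdot S_i,\qquad\sum_a[S_i^a,[H_K,S_i^a]]=-2F_i\cdot S_i .
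\]
Split $F_i=F_i^J+F_i^h+F_i^\kappa$ according to the three kinds of terms in $H_K$.

The part $F_i^h$ contributes $O(KN^{-1/2})=o(1)$.

For $F_i^J$, \eqref{eq:moments} gives $\E\av{F_i^J\cdot F_i^J}=O(1)$. By \eqref{eq:wigner} and Cauchy--Schwarz, we may replace $f(J)_{uv}$ by $\nu(f)\delta_{uv}$. The contribution is therefore
\[
-\frac{2\nu(f)}{3n}\sum_i\E\av{F_i^J\cdot S_i}+o(1)=-2\nu(f)\gamma_n(\lambda)+o(1).
\]

The part $F_i^\kappa$ occurs only in the graph model. There $F_i^\kappa=\kappa(M-S_i/n)$, where $M=\frac1n\sum_jS_j$. Put $M'=\frac1n\sum_i(f(J)_{ii}-\nu(f))S_i$. Up to $O(\kappa/n)$, the contribution is
\[
-\frac{2\kappa}3\,\E\big[\nu(f)\av{M\cdot M}+\av{M'\cdot M}\big]\le\frac\kappa{6\nu(f)}\,\E\av{M'\cdot M'}=O(\kappa/d)=o(1).
\]
Here we completed the square, and then used \eqref{eq:wigner} and $\kappa=\sqrt d$.
\end{proof}

We finish with the magnetization of $H_G$, taken without a field and without assuming \eqref{eq:hyp}. Since $\Tr H_G=0$, we have $\av{H_G}\le0$. By \eqref{eq:stein}, $\E\sum J_{uv}\av{B_{uv}}=O(n)$ uniformly in $d$. The remaining part of $H_G$ is $\frac\kappa2(n\,M\cdot M-3s)$. Hence $\limsup_n\E\av{M\cdot M}=O(d^{-1/2})$, as claimed after Theorem~\ref{thm:sparse}.

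\section{Disorder chaos for the 2-local model}\label{sec:chaos}

We use a Hermite expansion together with local sign symmetries, a method developed for classical spin glasses by Chatterjee~\cite{Ch} and by Chen, Kim, and Sen~\cite{CKS}.

\begin{proof}[Proof of Lemma~\ref{lem:chaos}]
Expand $C=C_{uv}$ in the orthonormal Hermite basis of functions of $g$. A multi-index $\alpha$ is a multigraph on $V$ with $|\alpha|$ edges. We have
\[
\E[C(g)C(g_t)]=\sum_\alpha(1-t)^{|\alpha|/2}\,\widehat C_\alpha^2,\qquad\widehat C_\alpha=\frac{\E\,\partial_g^\alpha C}{\sqrt{\alpha!}},\qquad\sum_\alpha\widehat C_\alpha^2\le S^4 .
\]
So it suffices to show that $\sum_{|\alpha|=k}\widehat C_\alpha^2\to0$ for each fixed $k$. Since $J=g/\sqrt N$, \eqref{eq:derivative} gives $\widehat C_\alpha^2=O(n^{-k})$.

A rotation by $\pi$ about an axis at one site is a unitary that negates the other two spin components at that site. Negating all couplings at those two vertices therefore multiplies $C$ by $-1$ if one of them is $u$ or $v$, and leaves $C$ unchanged otherwise. It follows that $\widehat C_\alpha=0$ unless both of the following hold:
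\begin{itemize}
\item the sites of $u$ and $v$ each meet at least one edge of $\alpha$;
\item no other site meets exactly one edge of $\alpha$, counted with multiplicity.
\end{itemize}
In particular the constant term vanishes. For $k\ge1$, counting the $2k$ endpoints shows that such an $\alpha$ meets at most $k-1$ other sites. There are $O(n^{k-1})$ such multigraphs, so $\sum_{|\alpha|=k}\widehat C_\alpha^2=O(1/n)$.
\end{proof}

\appendix
\section{The bottom of the spectrum}\label{app:edge}

In a sparse random graph, vertices of high degree produce eigenvalues far below $-2\sqrt d$. Following Fan and Montanari~\cite{FM}, we control them through the non-backtracking matrix $\mathcal B$.

For fixed $d>1$, with high probability $\mathcal B$ has one eigenvalue $d+o(1)$, and all its other eigenvalues have modulus at most $\sqrt d+o(1)$~\cite{BLM}. Let $\Delta$ be the diagonal matrix of degrees. The Ihara--Bass formula~\cite{Bass} states that
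\[
\det(\mathrm{Id}-t\mathcal B)=(1-t^2)^{|E(G)|-n}\det\big(\mathrm{Id}-t\bA+t^2(\Delta-\mathrm{Id})\big).
\]
With high probability the left side is nonzero for all $t\in[-1/(\sqrt d+1),0]$. The symmetric matrix on the right is positive definite at $t=0$, so it remains positive definite on this interval. At the left endpoint this yields
\begin{equation}\label{eq:bass}
\bA/\sqrt d\ \succeq\ -(1+d^{-1/2})\,\mathrm{Id}-\Delta/d .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
Fix $a$, and let $y_v=\sum_up(J)_{vu}X_u^a$. We regard $y_v$ as a vector for the inner product $(O,O')=\beta D(O,O')$, with norm $|\cdot|$. Then $\chi_n((2+\lambda)p^2)$ is the average over $a$ of $\E\,\Xi(y)$, where
\[
\Xi(y)=\frac1N\sum_v\Big(2|y_v|^2+\big(y_v,(Jy)_v\big)\Big).
\]
By \eqref{eq:moments}, $|y_v|$ and $|(Jy)_v|$ have bounded fourth moments. So $\Xi(y)$ is bounded in $L^2$, and we may ignore any event of probability $o(1)$. In the Gaussian models $\|J\|\le2+o(1)$ with high probability~\cite{AGZ}, which completes the proof for them.

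In the graph model we may assume \eqref{eq:bass}. Let $\bar y=\frac1n\sum_vy_v$ and $z_v=y_v-\bar y$. We have $J=\bA/\sqrt d-\frac{\sqrt d}n(\one\one^{\mathsf T}-\mathrm{Id})$ and $\sum_vz_v=0$, so \eqref{eq:bass} gives
\[
\Xi(z)\ge-\frac1n\sum_v\Big(d^{-1/2}+\Big|\frac{\deg v}d-1\Big|\Big)|z_v|^2 .
\]
The right side tends to $0$ in $L^1$, because $\E(\deg v/d-1)^2=O(1/d)$ and $\E|z_v|^4=O(1)$.

It remains to compare $\Xi(y)$ with $\Xi(z)$. Put $w=p(J)\one$, so that $\bar y=\frac1n\sum_uw_uX_u^a$. Then
\[
|\bar y|^2\le\beta\av{\bar y^2}\le\beta\,\frac{\|w\|_2^2}n\Big(\frac1{n^2}\sum_{u,v}\av{X_u^aX_v^a}^2\Big)^{1/2}.
\]
By \eqref{eq:moments} and Lemma~\ref{lem:field}, $\E|\bar y|^2\to0$. Finally,
\[
\Xi(y)-\Xi(z)=2|\bar y|^2+\frac2n\sum_v(J\one)_v\,(\bar y,y_v)-\frac{\one^{\mathsf T}J\one}n\,|\bar y|^2 .
\]
The first two terms tend to $0$ in $L^1$ by H\"older's inequality and \eqref{eq:moments}. So does the third, since $\E(\one^{\mathsf T}J\one/n)^2=O(1/n)$ and $\E|\bar y|^4=O(1)$. Hence $\E\,\Xi(y)\ge-o(1)$.
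\end{proof}

\end{document}
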